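# Rational points on Calabi–Yau varieties found through Kummer surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension at least three we exhibit a family of Calabi–Yau varieties over $\mathbb Q$ all of whose members satisfy the Hasse principle. When a member has local points everywhere, its rational points are dense in its real points. The varieties are fibred in Kummer surfaces, and the only condition on their equations is that a discriminant be squarefree. The proof uses the recent $2$-converse theorem for elliptic curves. Assuming finiteness of Tate–Shafarevich groups, it extends to all number fields and gives the Hasse principle for zero-cycles of degree one on families that include varieties of general type.

## 1. Introduction

Let $J$ be an abelian variety over a number field $k$. Its everywhere locally solvable $2$-coverings form the middle term of the exact sequence
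$$0\to J(k)/2J(k)\to \mathrm{Sel}_2(J)\to \text{Ш}(J)[2]\to 0.$$
The quotient of a $2$-covering by its natural involution is a Kummer variety, which is common to all quadratic twists of the covering. Logan and van Luijk [LvL] found a Brauer–Manin obstruction on one such K3 surface and deduced that infinitely many twists of a genus $2$ Jacobian have nontrivial Ш.

Skorobogatov conjectures that on a K3 surface there is no other obstruction. The known cases for Kummer surfaces [SSD, HS, Ha, Mo] impose arithmetic conditions on the equation, concerning Galois groups and the primes dividing discriminants. The example of [LvL] shows that the Hasse principle for Kummer surfaces needs some such condition. Our main theorem says that from dimension three onwards the arithmetic conditions can be replaced by one geometric condition.

**Theorem 1.** *Let $r\ge1$, and let $F,G\in\mathbb Q[t_0,\dots,t_r;x,y]$ be forms of bidegrees $(a,4)$ and $(b,4)$, with $a,b\geq 1$ of the same parity. Suppose that the product of their discriminants with respect to $(x,y)$ is a nonzero squarefree form in $t$. Let $X$ be a smooth projective model of the double cover*
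$$z^2=F(t;x_1,y_1)\,G(t;x_2,y_2)$$
*of $\mathbb P^r\times\mathbb P^1\times\mathbb P^1$. If $X$ has points over all completions of $\mathbb Q$, then $X(\mathbb Q)$ is nonempty and dense in $X(\mathbb R)$.*

The hypothesis holds on a dense Zariski open set of pairs $(F,G)$. For $a+b=2r+2$ the general member is a Calabi–Yau variety of dimension $r+2$. The theorem applies to every rational point of this open set, with no exceptional set of density zero.

Theorem 1 is a special case of a statement about $m\ge2$ forms $F_i(t;x,y)$ over $k$, of bidegrees $(a_i,n_i)$. We assume throughout that

* the $n_i$ are even and at least $4$;
* the $a_i$ are positive and all of the same parity;
* $\Delta=\Delta_1\cdots\Delta_m$ is nonzero and squarefree, where $\Delta_i(t)$ is the discriminant of $F_i$.

Let $X$ be a smooth projective model of
$$z_i^2=F_1(t;x_1,y_1)F_i(t;x_i,y_i),\qquad 2\le i\le m. \tag{1}$$
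We write $(\mathrm H_k)$ for the following statement: $\text{Ш}(J)[2^\infty]$ is finite whenever $J$ is the Jacobian of a curve $w^2=f(x,y)$ over $k$, with $\deg f$ among the $n_i$, and $\mathrm{Sel}_2(J)$ has order $2$.

**Theorem 2.**

1. *Assume $(\mathrm H_k)$, and suppose that all $n_i$ equal $4$. If $X$ has points everywhere locally, then $X(k)$ is Zariski dense, and it is dense in $X(k_v)$ for each real place $v$.*
2. *Let the $n_i$ be arbitrary, and assume $(\mathrm H_{k'})$ for all extensions $k'/k$ of odd degree. If $X$ has a zero-cycle of degree one over every completion of $k$, then it has one over $k$.*

OpenAI [OA] has shown that an elliptic curve over $\mathbb Q$ whose $2^\infty$-Selmer group has corank at most $1$ has finite Ш; see also [CTS, Theorem 1.2]. So $(\mathrm H_{\mathbb Q})$ holds when all $n_i=4$, and Theorem 1 follows from Theorem 2. This is our only use of that preprint. Part 2 is a case of Colliot-Thélène's conjecture on zero-cycles.

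Our method combines Swinnerton-Dyer's descent with the fibration method. The closest earlier work is that of Harpaz and Skorobogatov [HS, Theorem A], which Colliot-Thélène and Skorobogatov [CTS, Theorem 2.1] made unconditional over $\mathbb Q$ using [OA]. It treats one surface $z^2=f_1(x_1)f_2(x_2)$ with quartics $f_i$ satisfying arithmetic conditions. For two quartics our Proposition 3.1.4 is in substance theirs. We prove it in all genera, using the twisting technique of Mazur and Rubin [MR]. To reach every real component we vary a second descent by a reciprocity law, an idea found in [Sm], [Ha] and [Mo].

We do not prove Skorobogatov's conjecture for the Kummer surfaces excluded by the known arithmetic conditions, nor weak approximation on $X$ at finite places.

In Section 2 we study the geometry of $X$ and find fibres with good arithmetic properties. In Section 3 we find points on those fibres and apply the result to Borcea–Voisin fourfolds.

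## 2. The geometry of the varieties

### 2.1. The varieties

Let $X^\circ$ be the affine variety (1) in the chart $t_0=y_1=\dots=y_m=1$, with $\Delta$ and all $F_i$ inverted. It is étale of degree $2^{m-1}$ over an open subset of affine space. For $\Delta(t)\neq0$ and $d\ne0$, consider the smooth curves
$$C^d_{i,t}:\quad w^2=d\,F_i(t;x,y).$$
If $t_0\neq0$, points $(x_i,1,w_i)$ on these curves with $w_i\ne0$ give a point of $X^\circ$ above $t/t_0$, by
$$z_i=w_1w_i\big/\big(d\,t_0^{(a_1+a_i)/2}\big). \tag{2}$$
Over any field, every point of the fibre arises in this way, with $d=F_1(t;x_1,1)$. In particular $X^\circ$ is geometrically integral. When $m=2$ and $n_1=n_2=4$, the fibres are open subsets of Kummer surfaces.

**Lemma 2.1.1.** *Let $R$ be a complete discrete valuation ring of residue characteristic $0$ or greater than $n$. Let $f$ be a binary form of degree $n\geq 4$ over $R$ whose discriminant has valuation $1$. Then the reduction of $f$ has one double root and $n-2$ simple roots. Near the double root, $f$ is a unit times $x^2-\pi$, for a suitable coordinate $x$ and uniformizer $\pi$. In particular, inertia acts on the roots of $f$ through a transposition.*

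**Proof.** Up to a unit, the discriminant is the determinant of the Sylvester matrix of the two partial derivatives. The reduction of this matrix therefore has corank $1$. Hence $\bar f\ne0$, and the corank equals $n$ minus the number of distinct roots of $\bar f$. By Hensel's lemma the double root lifts to a quadratic factor of $f$, whose discriminant has valuation $1$. Now complete the square. $\square$

**Remark 2.1.2.** General forms $F_i$ satisfy our hypothesis on $\Delta$. It suffices to check this on a line in $\mathbb P^r$. There $F_i$ defines a morphism to the projective space of binary forms. By Kleiman's theorem, a general translate of this morphism meets the discriminant hypersurface transversally. Composing with general automorphisms of the line makes the $\Delta_i$ coprime.

**Proposition 2.1.3.** *Suppose $m=2$, $n_1=n_2=4$ and $a_1+a_2=2r+2$. Suppose that the divisors $F_1=0$ and $F_2=0$ in $P=\mathbb P^r\times\mathbb P^1\times\mathbb P^1$ are smooth and meet transversally. Then $X$ can be chosen with trivial canonical bundle and $H^j(X,\mathcal O_X)=0$ for $0<j<r+2$.*

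**Proof.** The branch divisor has class $-2K_P$. The double cover therefore has trivial dualizing sheaf, and its structure sheaf pushes forward to $\mathcal O_P\oplus\omega_P$. It has transversal $A_1$ singularities along $F_1=F_2=0$ and is smooth elsewhere. These singularities are rational, and blowing them up gives a crepant resolution. $\square$

By Bertini's theorem, general $F_1,F_2$ satisfy the smoothness and transversality assumptions.

### 2.2. Fields of definition

Let $f$ be a separable binary form of even degree $n\ge4$ with set of roots $\Omega$. Let $J^d$ be the Jacobian of $C^d: w^2=df$. For every $d$, the module $M=J^d[2]$ is the group of even subsets of $\Omega$ modulo complementation, and its Weil pairing $\langle\ ,\ \rangle:M\times M\to\mathbb F_2$ does not depend on $d$.

The odd subsets modulo complementation form a torsor under $M$. We call its class $c$. Let $h$ be the hyperelliptic divisor class. Sending an odd subset $I$ to $\sum_{\omega\in I}(\omega,0)-\frac{|I|-1}2h$ embeds this torsor in $\mathrm{Pic}^1_{C^d}$. So $c$ maps to $[\mathrm{Pic}^1_{C^d}]$ in $H^1(k,J^d)$.

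**Lemma 2.2.1.** *The $S_n$-module $M$ is simple, and $H^1(S_n,M)=\{0,c\}$ with $c\ne0$. The fixed space of an $(n-1)$-cycle is zero, and that of an $(n-2)$-cycle has dimension $1$.*

**Proof.** If $I$ represents a nonzero element, choose $i\in I$ and $j\notin I$. Then $(i\,j)I-I=\{i,j\}$, and the pairs generate $M$. So $M$ is simple. A permutation with a fixed point cannot send a subset to its complement, so its fixed space comes from the even unions of its orbits. This gives the last assertion. No odd partition is fixed by $S_n$, so $c\neq 0$.

As $S_{n-1}$-modules we have $\mathbb F_2^{n-1}\cong M\oplus\mathbb F_2$. By Shapiro's lemma, both $H^1(S_{n-1},\mathbb F_2^{n-1})$ and $H^1(S_{n-1},\mathbb F_2)$ have order $2$. Hence $H^1(S_{n-1},M)=0$. Every class in $H^1(S_n,M)$ is therefore represented by a cocycle vanishing on $S_{n-1}$. Such a cocycle is determined by its value on $(n-1\ \,n)$. That transposition commutes with $S_{n-2}$, so the value lies in $M^{S_{n-2}}$, which has order $2$. $\square$

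**Lemma 2.2.2.** *If $r=1$, the Galois group of $F_1\cdots F_m$ over $\bar k(\mathbb P^1)$ is $\prod_iS_{n_i}$.*

**Proof.** By Lemma 2.1.1, the curve $F_i=0$ in $\mathbb P^1\times\mathbb P^1$ is smooth and contains no fibre. It is ample, hence connected, hence irreducible. So the Galois group is transitive on the roots of $F_i$.

The group is generated by its inertia subgroups. As $\Delta$ is squarefree, each nontrivial one is generated by a transposition in a single factor. A transitive group generated by transpositions is the full symmetric group, and the lemma follows. $\square$

### 2.3. Admissible fibres

By the Weil bound we can fix $B\ge\max n_i$ with the following property. Over a finite field of characteristic greater than $B$, a curve $w^2=f(x,y)$ has a smooth rational point whenever $f$ has degree $n_i$ and at least $n_i-1$ distinct roots. Call a prime of $k$ *large* if its residue characteristic exceeds $B$. Lemma 2.1.1 and Hensel's lemma give:

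$(\ast)$ If $f$ has degree $n_i$, is integral at a large prime $v$, and $\mathrm{ord}_v\,\mathrm{disc} f\le1$, then $w^2=uf$ has a $k_v$-point for every $v$-adic unit $u$.

**Definition 2.3.1.** Separable binary forms $f_1,\dots,f_m$ over $k$, of degrees $n_i$, are *admissible* if the following conditions hold.

* **(A1)** The Galois group of $f_1\cdots f_m$ is $\prod_i S_{n_i}$.
* **(A2)** There are large primes $\mathfrak p_1,\dots,\mathfrak p_m$, at which all $f_j$ are integral, with $\mathrm{ord}_{\mathfrak p_i}\mathrm{disc} f_j=\delta_{ij}$.
* **(A3)** For every place $v$ there is $d_v\in k_v^*$ such that all the curves $w^2=d_vf_i$ have $k_v$-points.

Call $t\in k_v^{r+1}$ *solvable* if $\Delta(t)\ne0$ and the forms $F_i(t;x,y)$ satisfy (A3) at $v$. This is an open condition. It is invariant under scaling $t$, because the $a_i$ have the same parity. If $X(k_v)\ne\emptyset$, then $X^\circ(k_v)\neq\emptyset$, so solvable vectors exist.

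**Proposition 2.3.2.** *Suppose that $X$ has points everywhere locally. Let $S$ be a finite set of places, and let $t_v$ be solvable for $v\in S$. Then there is $t\in k^{r+1}$, arbitrarily close to the $t_v$, such that the forms $F_i(t;x,y)$ are admissible.*

**Proof.** Fix $t^*\in k^{r+1}$ with $\Delta(t^*)\neq0$. Enlarge $S$, choosing solvable $t_v$ at the new places, so that it contains the archimedean places and $t^*$ is solvable outside $S$. This is possible by $(\ast)$.

The polynomial $\Delta(t'+\lambda t^*)$ is squarefree in the variables $(t',\lambda)$, and its leading coefficient in $\lambda$ is $\Delta(t^*)$. Its discriminant in $\lambda$ is thus a nonzero polynomial in $t'$. Choose $t'\in k^{r+1}$ close to the $t_v$ at which this discriminant does not vanish. The binary form $\Delta(\mu t'+\lambda t^*)$ is then squarefree.

Choose a finite set $S'\supset S$ outside which all primes are large, the forms $F_i(\mu t'+\lambda t^*;x,y)$ are integral, and $\Delta(\mu t'+\lambda t^*)$ has nonzero squarefree reduction. Let $v\notin S'$. By Lemma 2.1.1, applied to the pencil over the residue field, every member of the reduced pencil has at least $n_i-1$ distinct roots. Scaling $(\mu,\lambda)$ to be primitive, we see that every vector $t'+\lambda t^*$ with $\lambda\in k_v$ and $\Delta\neq0$ is solvable.

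A nonconstant polynomial has roots modulo infinitely many primes. So there are distinct $\mathfrak p_i\notin S'$ such that $\Delta_i(t'+\lambda t^*)$ has a root modulo $\mathfrak p_i$. This is a simple root of the reduction of $\Delta$. It therefore has an integral lift $\lambda_i$ with $\mathrm{ord}_{\mathfrak p_i}\Delta_j(t'+\lambda_it^*)=\delta_{ij}$.

By Lemma 2.2.2 and Hilbert's irreducibility theorem with weak approximation [Ek], there is $\lambda\in k$ such that $t=t'+\lambda t^*$ satisfies (A1) and

* $\lambda$ is as small as we like at the places of $S$;
* $\lambda$ is as large as we like at the places of $S'\setminus S$;
* $\lambda$ is close to $\lambda_i$ at $\mathfrak p_i$.

The third condition gives (A2). At $S$ the vector $t$ is close to $t'$, and at $S'\setminus S$ the vector $t/\lambda$ is close to $t^*$. So (A3) holds too. $\square$

## 3. Arithmetical applications

### 3.1. Selmer groups of twists

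In Sections 3.1 and 3.2 we fix admissible forms $f_1,\dots,f_m$, with splitting field $l$. We write $C_i^d,J_i^d,M_i,c_i$ for the objects of Section 2.2, and put $D_i=\mathrm{disc} f_i$. All the groups $\mathrm{Sel}_2(J_i^d)$ lie in $H^1(k,M_i)$. They are defined by the local conditions
$$\mathcal L_{i,v}^d=\mathrm{im}\big(\delta\colon J_i^d(k_v)/2\to H^1(k_v,M_i)\big),$$
each of which is its own annihilator under the local Tate pairing.

**Lemma 3.1.1.** *Let $v$ be a large prime at which $f_i$ is integral.*

1. *If $\mathrm{ord}_vD_i\le1$ and $\mathrm{ord}_vd$ is even, then $\mathcal L^d_{i,v}=H^1_{\rm ur}(k_v,M_i)$.*
2. *If $\mathrm{ord}_vD_i=0$ and $\mathrm{ord}_vd$ is odd, then $\mathcal L^d_{i,v}\cap H^1_{\rm ur}(k_v,M_i)=0$.*

**Proof.** (1) We may assume that $d$ is a unit. By Lemma 2.1.1, the equation $w^2=df_i$ defines a regular model with geometrically integral special fibre. Its $\mathrm{Pic}^0$ is the Néron model of $J_i^d$ [BLR, 9.5, Theorem 1], which therefore has connected fibres. So $J_i^d(k_v^{\rm ur})$ is $2$-divisible, and $\mathcal L_{i,v}^d\subset H^1_{\rm ur}$. Both groups have order $\#M_i(k_v)$.

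(2) Inertia acts on $J_i^d[2^\infty]$ through $\pm1$, nontrivially. Hence every class in $J_i^d(k_v)/2$ is represented by some $P\in M_i(k_v)$. If $2Q=P$ and $\sigma$ is an inertia element acting as $-1$, then $\sigma Q-Q=P$. So $\delta(P)$ is ramified unless $P=0$. $\square$

Fix a finite set $S$ of places that contains the archimedean places and the $\mathfrak p_i$. We choose it so that $\mathcal O_S$ is a principal ideal domain, and so that outside $S$ all primes are large, the $f_i$ are integral and the $D_i$ are units. For finite $T\supset S$ put
$$K_T=l\big(\sqrt{u}:u\in\mathcal O_T^*\big).$$
The maximal abelian subextension of $l/k$ is $k(\sqrt{D_1},\dots,\sqrt{D_m})$. Therefore
$$\mathrm{Gal}(K_T/k)=\Big\{(\sigma,\varepsilon)\in\prod_j S_{n_j}\times\mathrm{Hom}(\mathcal O_T^*,\pm1):\ \mathrm{sgn}\,\sigma_j=\varepsilon(D_j)\text{ for all }j\Big\}. \tag{3}$$

**Lemma 3.1.2.** *Let $e_v\in k_v^*$ for $v\in T$, and put $\varepsilon(u)=\prod_{v\in T}(u,e_v)_v$. Let $\mathfrak q\notin T$ be a prime with $\left(\frac u{\mathfrak q}\right)=\varepsilon(u)$ for all $u\in\mathcal O_T^*$. Then there is $e\in k^*$, in the square class of $e_v$ for each $v\in T$, whose valuation outside $T$ is odd exactly at $\mathfrak q$.*

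**Proof.** The idèle class group is the quotient of $\prod_{v\in T}k_v^*\times\prod_{v\notin T}\mathcal O_v^*$ by $\mathcal O_T^*$. The character $(x_v)\mapsto\left(\frac{x_{\mathfrak q}}{\mathfrak q}\right)\prod_{v\in T}(x_v,e_v)_v$ descends to this quotient. Take $k(\sqrt e)$ to be the corresponding extension. $\square$

**Lemma 3.1.3.** *A cocycle whose class lies in $H^1(k,M_i)\setminus\{0,c_i\}$ restricts to a surjective homomorphism $G_{K_T}\to M_i$.*

**Proof.** Let $N$ be the kernel of the map from $\Gamma=\mathrm{Gal}(K_T/k)$ onto $S_{n_i}$. By (3), $\Gamma$ contains $A_{n_i}$ as a subgroup commuting with $N$. Lemma 2.2.1 gives $M_i^{A_{n_i}}=0$, so $\mathrm{Hom}_\Gamma(N,M_i)=0$. By inflation and restriction,
$$H^1(\Gamma,M_i)=H^1(S_{n_i},M_i)=\{0,c_i\}.$$
The restriction of our cocycle to $G_{K_T}$ is thus a nonzero equivariant homomorphism. It is surjective because $M_i$ is simple. $\square$

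Call $d\in k^*$ *good* if it has even valuation at every $\mathfrak p_i$ and all the $C_i^d$ have points everywhere locally. For good $d$ we have $c_i\in\mathrm{Sel}_2(J_i^d)$.

**Proposition 3.1.4.** *There is a good $d$ with $\mathrm{Sel}_2(J_i^d)=\{0,c_i\}$ for all $i$. At the real places, $d$ can be given any signs allowed by* (A3).

**Proof.** We first find a good $d$. For $v\in S$ take $e_v=d_v$ as in (A3); by $(\ast)$ we may take $e_{\mathfrak p_i}=1$. Let $\varepsilon$ be the character of Lemma 3.1.2 for $T=S$. Let $\sigma_j$ be the identity or a transposition, according to the sign $\varepsilon(D_j)$. By (3) and Chebotarev's theorem, some $\mathfrak q\notin S$ has Frobenius $(\sigma,\varepsilon)$. Let $d$ be the element given by Lemma 3.1.2. Each $f_j$ has a root in $k_{\mathfrak q}$, and $(\ast)$ applies at the other primes outside $S$. So $d$ is good.

Now let $d$ be good, and suppose that a cocycle $\xi$ represents a class in $\mathrm{Sel}_2(J_i^d)\setminus\{0,c_i\}$. We will make this Selmer group smaller without changing the others or the real signs of $d$. The proposition then follows by induction.

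Let $T$ consist of $S$ and the primes at which $d$ has odd valuation. Take $e_{\mathfrak p_i}$ to be a nonsquare unit, and $e_v=1$ at the other places of $T$. Then $\varepsilon(u)=(-1)^{\mathrm{ord}_{\mathfrak p_i}u}$, so $\varepsilon(D_j)=-1$ exactly when $j=i$. Let $\sigma_i$ be an $(n_i-2)$-cycle, and let $\sigma_j$ be an $(n_j-1)$-cycle for $j\ne i$.

By (3), the pair $(\sigma,\varepsilon)$ lifts to some $\gamma\in G_k$. The subspace $(\sigma_i-1)M_i$ is proper. By Lemma 3.1.3, after multiplying $\gamma$ by an element of $G_{K_T}$ we have $\xi(\gamma)\notin(\sigma_i-1)M_i$. Choose $\mathfrak q\notin T$ with Frobenius $\gamma$ in a finite Galois extension that contains $K_T$ and through which $\xi$ factors. Let $e$ be given by Lemma 3.1.2.

The element $de$ is good. Indeed, $(\ast)$ applies at $\mathfrak p_i$ and outside $T\cup\{\mathfrak q\}$, every $f_j$ has a root in $k_{\mathfrak q}$, and $e$ is a square at the remaining places. By Lemma 3.1.1(1), we have $\mathcal L^{de}_{j,v}=\mathcal L^d_{j,v}$ for all $j$ and all $v\neq\mathfrak q$, including $v=\mathfrak p_i$.

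The group $H^1(k_{\mathfrak q},M_j)$ has order $(\#M_j^{\sigma_j})^2$. It vanishes for $j\ne i$, so those Selmer groups do not change.

For $j=i$, the subgroup $H^1_{\rm ur}$ has order $2$, is generated by $\xi_{\mathfrak q}$, and is its own annihilator. Let $\zeta\in\mathrm{Sel}_2(J_i^{de})$. The invariant of $\xi\cup\zeta$ vanishes at every $v\ne\mathfrak q$, hence also at $\mathfrak q$. So $\zeta_{\mathfrak q}$ is unramified, and it is zero by Lemma 3.1.1(2). It follows that $\mathrm{Sel}_2(J_i^{de})$ is a subgroup of $\mathrm{Sel}_2(J_i^d)$ that does not contain the class of $\xi$. $\square$

**Corollary 3.1.5.** *Assume $(\mathrm H_k)$, and let $d$ be good with $\mathrm{Sel}_2(J_i^d)=\{0,c_i\}$. Then $C_i^d$ has a divisor of degree one. If $n_i=4$, it has infinitely many $k$-points.*

**Proof.** The finite group $\text{Ш}(J_i^d)[2^\infty]$ is cyclic, since its $2$-torsion is generated by the image of $c_i$. The Cassels–Tate pairing on it is nondegenerate and antisymmetric, so its order is at most $2$. By Poonen and Stoll [PS], the order is a square when the curve has points everywhere locally. So the group is trivial, and $\mathrm{Pic}^1_{C_i^d}$ has a $k$-point.

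The obstruction in $\mathrm{Br}\,k$ to representing this class by a divisor over $k$ vanishes locally, hence globally. If $n_i=4$, Riemann–Roch gives a $k$-point. Finally, $J_i^d(k)/2\neq0$ and $J_i^d(k)[2]=0$, so $J_i^d(k)$ is infinite. $\square$

### 3.2. Real points

In this section all $n_i$ equal $4$. We assume $(\mathrm H_k)$ and fix a real place $v_0$. The rational points of Corollary 3.1.5 may lie on only one of two real components. We show that a further twist lets us choose the component.

**Proposition 3.2.1.** *Let $d$ be as in Proposition 3.1.4, and let $R_i\in C_i^d(k_{v_0})$. There is $e\in k^*$, positive at $v_0$, with the following property. If we identify each $C_i^{de}$ with $C_i^d$ over $k_{v_0}$, using the same square root of $e$, then $R_i$ lies in the closure of $C_i^{de}(k)$ for every $i$.*

**Proof.** Write $E_i=J_i^d$. Let $I$ be the set of $i$ such that $E_i(k_{v_0})$ is disconnected and $c_i$ is trivial at $v_0$. Our $e$ will be such that $de$ is good and has the same Selmer groups as $d$. By Corollary 3.1.5, the closure of $C_i^{de}(k)$ is then a nonempty union of real components. For $i\notin I$ it is the whole real locus: either that locus is connected, or a rational point of the Jacobian with class $c_i$ lies off the identity component. So only $i\in I$ needs attention.

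*Step 1: cochains.* Let $i\in I$, and fix $Q_i\in C_i^d(k)$. Choose a geometric Weierstrass point $\omega_i$ of $C_i^d$. The cocycle $\alpha_i(g)=g\omega_i-\omega_i$ represents $c_i$.

The group $\mathrm{Sel}_2(E_i)$ has zero image at $v_0$. By Poitou–Tate duality there is a cocycle $\beta_i$ that lies in $\mathcal L^d_{i,v}$ for every $v\ne v_0$ and pairs nontrivially with the nonzero element of $\mathcal L^d_{i,v_0}$. Its class is neither $0$ nor $c_i$.

The class $\beta_i\cup\alpha_i\in\mathrm{Br}(k)[2]$ is everywhere locally trivial, hence zero. Choose $\psi_i:G_k\to\mathbb F_2$ with coboundary $\partial\psi_i=\beta_i\cup\alpha_i$, that is,
$$\psi_i(gh)=\psi_i(g)+\psi_i(h)+\langle\beta_i(g),g\alpha_i(h)\rangle. \tag{4}$$
Let $K_0\supset l$ be a finite Galois extension of $k$ through which all these cochains factor. Let $T$ contain $S$, the primes ramified in $K_0$, and the primes at which $d$ has odd valuation.

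Consider $\gamma\in G_k$ whose image in (3) has $\varepsilon=1$ and every $\sigma_j$ a $3$-cycle. Then $\gamma-1$ is invertible on $M_i$. Define $b_i\in M_i$ by $\gamma b_i-b_i=\alpha_i(\gamma)$, and put
$$\Psi_i(\gamma)=\psi_i(\gamma)+\langle\beta_i(\gamma),\gamma b_i\rangle .$$

*Step 2: the values $\Psi_i(\gamma)$, for $i\in I$, can be prescribed.* Fix $i$. Let $h\in G_k$ act as a double transposition on the roots of $f_i$ and trivially on the roots of the other $f_j$. Then $h$ acts trivially on every $M_j$, and $\alpha_i(h)\ne0$. By Lemma 3.1.3 there is $h'\in G_{K_T}$ with $\langle\beta_i(h'),\alpha_i(h)\rangle=1$.

The commutator $\kappa=hh'h^{-1}h'^{-1}$ lies in $G_{K_T}$, and all $\alpha_j$ and $\beta_j$ vanish on it. Applying (4) to $hh'=\kappa h'h$ gives
$$\psi_j(\kappa)=\langle\beta_j(h'),\alpha_j(h)\rangle=\delta_{ij}.$$
Replacing $\gamma$ by $\kappa\gamma$ therefore changes $\Psi_i$ and no other $\Psi_j$.

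*Step 3: the twist.* Choose $\gamma$ so that $\Psi_i(\gamma)=0$ exactly when $R_i$ and $Q_i$ lie on the same real component. Choose $\mathfrak q\notin T$, and a place of $\bar k$ above it, with Frobenius $\gamma$ in $K_0K_T$. Apply Lemma 3.1.2 with all $e_v=1$.

The resulting $e$ is a square at all places of $T$. Every $f_j$ has a root in $k_{\mathfrak q}$, and $H^1(k_{\mathfrak q},M_j)=0$. As in Proposition 3.1.4, it follows that $de$ is good and has the same Selmer groups as $d$. Pick $Q_i'\in C_i^{de}(k)$, and use $\sqrt e$ to view it as a geometric point of $C_i^d$. It remains to show that $Q'_i$ and $Q_i$ lie on the same real component exactly when $\Psi_i(\gamma)=0$.

*Step 4: reciprocity.* We drop the index $i$. Let $\chi:G_k\to\{0,1\}$ be the character of $k(\sqrt e)$. The points $p=Q-\omega$ and $p'=Q'-\omega$ of $E(\bar k)$ satisfy
$$gp=p+\alpha(g),\qquad gp'=(-1)^{\chi(g)}p'+\alpha(g).$$
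Choose $s$ with $2s=p'-p=Q'-Q$, and put
$$\eta(g)=gs-s+\chi(g)p'.$$
The two identities show that $\eta$ takes values in $M$ and that $\partial\eta(g,h)=\chi(h)\alpha(g)$. In other words, $\partial\eta=\alpha\cup\chi$. Hence
$$Z=\beta\cup\eta+\psi\cup\chi$$
is a $2$-cocycle, and it defines an element of $\mathrm{Br}(k)[2]$. We compute its local invariants.

* If $v\notin T\cup\{\mathfrak q\}$, then $E$ has good reduction, and $s$ and $p'$ are defined over $k_v^{\rm ur}$. All the cochains are unramified, so the invariant is zero.
* If $v\in T$, then $\chi$ vanishes locally, and $\eta$ represents $\delta(Q'-Q)$. The invariant is that of $\beta\cup\delta(Q'-Q)$. It vanishes for $v\ne v_0$. At $v_0$ it vanishes exactly when $Q'$ and $Q$ lie on the same component.
* At $\mathfrak q$ we have $\alpha=\partial b$. So $\eta+b\cup\chi$ is a cocycle, and it is a coboundary because $H^1(k_{\mathfrak q},M)=0$. Thus $Z$ is cohomologous to $(\psi+\beta\cup b)\cup\chi$. The first factor is an unramified character with value $\Psi(\gamma)$ on Frobenius, and $\chi$ is ramified. The invariant is $\Psi(\gamma)/2$.

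The invariants add up to zero, which proves the claim of Step 3. $\square$

### 3.3. Proof of Theorem 2

(1) By Proposition 2.3.2, the vectors $t\in k^{r+1}$ that give admissible forms are Zariski dense. For each of them with $t_0\ne0$, Proposition 3.1.4 and Corollary 3.1.5 give a $d$ such that every $C^d_{i,t}$ has infinitely many $k$-points. By (2), the $k$-points are Zariski dense in the fibre above $t/t_0$. Hence they are Zariski dense in $X$.

Let $v_0$ be real. Since $X^\circ(k_{v_0})$ is dense in $X(k_{v_0})$, it suffices to approximate a point $P\in X^\circ(k_{v_0})$. Choose $t$ giving admissible forms, close to the $t$-coordinates of $P$. Its fibre contains a real point $P'$ close to $P$. This point comes from points $R_i$ on the curves $C^{d_{v_0}}_{i,t}$, for some sign $d_{v_0}$. Apply Proposition 3.1.4 with this sign, and then Proposition 3.2.1. Scaling all the $w_i$ by the same square root is compatible with (2). So $P'$ lies in the closure of $X^\circ(k)$.

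(2) The variety $X$ has $k_v$-points for all but finitely many $v$. The exceptional places are finite, and at each of them $X$ has a point over an extension of odd degree. Enlarge these extensions so that they have the same odd degree $N$. By weak approximation and Krasner's lemma, they are the completions of a single extension $k'/k$ of degree $N$. Then $X_{k'}$ has points everywhere locally.

Apply Propositions 2.3.2 and 3.1.4 and Corollary 3.1.5 over $k'$. We obtain curves $C^d_{i,t}$, with $t_0\neq0$, each having a divisor of degree one. These divisors can be moved off the locus $wy=0$. By (2), their product gives a zero-cycle of degree one on $X^\circ_{k'}$, and hence one of degree $N$ on $X$. Since $X$ also has a zero-cycle of degree $2^{m-1}$, it has one of degree one. $\square$

### 3.4. Explicit families

Given two K3 surfaces with non-symplectic involutions, the Borcea–Voisin construction resolves the quotient of their product by the diagonal involution. We apply Theorem 2 to two families of this kind. The conclusions of that theorem pass between stably birational smooth projective varieties.

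**Corollary 3.4.1.** *Let $G_1(s;x,y)$ and $G_2(s';x,y)$ be forms of bidegree $(4,4)$ on $\mathbb P^1\times\mathbb P^1$ over $\mathbb Q$, each with nonzero squarefree discriminant with respect to $(x,y)$. Let $Y$ be the Borcea–Voisin fourfold of the K3 surfaces $w^2=G_1$ and $w^2=G_2$. If $Y$ has points everywhere locally, then $Y(\mathbb Q)$ is nonempty and dense in $Y(\mathbb R)$.*

**Proof.** Regard both forms as forms in $t=(s,s')\in\mathbb P^3$. Their discriminants involve disjoint variables, so the product is squarefree. The variety $X$ of Theorem 1 is birational to $Y\times\mathbb P^1$. $\square$

**Corollary 3.4.2.** *Let $g_1,\dots,g_m$ be nonsingular forms over $k$, of even degrees $n_i\ge4$, in disjoint sets of at least three variables each. Let $Y$ be a smooth projective model of the cover $z_i^2=g_1g_i$ $(2\le i\le m)$ of a product of projective spaces. Then both parts of Theorem 2 hold for $Y$.*

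**Proof.** Let $t$ consist of the coordinates of pairs of vectors $(u_i,u_i')$, and put $F_i=g_i(xu_i+yu_i')$. This form has bidegree $(n_i,n_i)$. Taking $x_iu_i+u_i'$ as a new variable in place of $u_i'$ shows that $X$ is birational to the product of $Y$ with a projective space. The $\Delta_i$ involve disjoint variables, so it remains to show that each is squarefree.

A general line meets $g_i=0$ transversally, so $\Delta_i\neq0$. The dependent pairs $(u_i,u_i')$ have codimension at least $2$. The other zeros of $\Delta_i$ are the bases of tangent lines to the smooth irreducible hypersurface $g_i=0$, and these form an irreducible set. So $\Delta_i$ is a constant times a power of an irreducible polynomial.

A general tangent line to a smooth plane section has one contact of order two and is otherwise transversal. Move it in a direction transversal to the hypersurface at the point of contact. Then $\Delta_i$ vanishes to order one, so the power is $1$. $\square$

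For two ternary sextics, $Y$ is the Borcea–Voisin fourfold of two arbitrary smooth double planes of K3 type. For two ternary forms of degree at least $8$, it is of general type. For quartic forms over $\mathbb Q$, no finiteness hypothesis is needed: any finite set of nonsingular quartic forms in at least three variables represents a common class of $\mathbb Q^*/\mathbb Q^{*2}$ as soon as it does so over every completion.
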